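# The h-principle for free maps in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A map of an $n$-manifold to $\mathbb R^q$ is *free* if its first and second partial derivatives are linearly independent at every point. This forces $q\ge n(n+3)/2$. Gromov and Eliashberg proved the h-principle when the inequality is strict. We prove it in the critical dimension $q=n(n+3)/2$ for every $n\ge2$. The result is parametric, relative and $C^1$-dense, and it extends to free maps of every order $k\ge2$ into any manifold with an affine connection. In particular, a closed $n$-manifold $M$ embeds freely in $\mathbb R^{n(n+3)/2}$ if and only if $TM\oplus\operatorname{Sym}^2TM$ is trivial. The main tool is a version in several variables of the "phone wire" that Saldanha and Shapiro use for locally convex curves.

## 1. Introduction

### 1.1. The problem and previous results

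Free maps were introduced by Nash [N] in his proof of the isometric embedding theorem. Gromov and Eliashberg [GE], [G] showed that free maps $M^n\to\mathbb R^q$ satisfy the h-principle if $q>n(n+3)/2$ or if $M$ is open. The case of closed manifolds in the critical dimension was left open. For decades it was not even known whether the 2-torus has a free map to $\mathbb R^5$; see [G, §1.1.4] and [D1].

The best previous results that I know of for closed manifolds in the critical dimension construct examples. I follow the account in [T].

* The Veronese map gives free maps of $S^n$ and $\mathbb{RP}^n$.
* De Leo (2026) constructed free maps of all closed surfaces and of the tori of dimension at most 5 [D2], and then of all tori [D3].
* Trinh (September 2026) constructed free maps of $S^3\times S^1$ and $\mathbb{RP}^3\times S^1$ [T]. These were the first examples beyond spheres, projective spaces, tori and surfaces. He asked about $S^2\times S^1$ and $\mathbb{RP}^2\times S^1$.

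We prove the full h-principle. It gives a necessary and sufficient condition for existence and determines the weak homotopy type of the space of free maps.

### 1.2. Results

All maps are smooth unless stated otherwise. Let $M$ be an $n$-manifold without boundary. Let $T^{(k)}M$ be its tangent bundle of order $k$ [P], [F]. In coordinates, its fibre has the basis $\partial^\alpha$, $1\le|\alpha|\le k$. It is isomorphic to $\bigoplus_{j=1}^k\operatorname{Sym}^jTM$. From now on $q$ denotes its rank:
$$q=\binom{n+k}{k}-1 .$$
For $k=2$ this is $n(n+3)/2$.

Let $N$ be a $q$-manifold without boundary, with an affine connection. A map $f:M\to N$ defines a bundle map
$$d^kf:T^{(k)}M\to f^*TN,\qquad (d^kf)_x(\partial^\alpha)=\partial^\alpha\big(\exp_{f(x)}^{-1}\circ f\big)(x).$$
We call $f$ **$k$-free** if $d^kf$ is an isomorphism. For $N=\mathbb R^q$ this says that the Wronskian $\det(\partial^\alpha f)_{1\le|\alpha|\le k}$ has no zeros. Thus 2-free means free. For $n=1$ and $N=S^k$, the $k$-free maps are the locally convex curves of [SS].

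A **formal $k$-free map** is a pair $(f,F)$, where $f:M\to N$ is any map and $F:T^{(k)}M\to f^*TN$ is a bundle isomorphism. The pair is **holonomic** where $F=d^kf$. It is **$r$-holonomic** if $F=d^kf$ on the subbundle $T^{(r)}M$. Every pair is 0-holonomic.

We also consider smooth families of pairs, parametrized by a compact manifold $P$, possibly with boundary. Derivatives and jets are always taken along $M$ only.

**Theorem 1.** *Let $n\ge2$, $k\ge2$ and $0\le r\le k-1$. Let $(f,F)$ be a family of $r$-holonomic formal $k$-free maps $M\to N$ that is holonomic near a closed set $A\subset P\times M$. Let $\mathcal O\subset P\times J^r(M,N)$ be an open neighbourhood of the image of $j^rf$.*

*Then there is a homotopy $(f^s,F^s)$, $s\in[0,1]$, of families of $r$-holonomic formal $k$-free maps such that:*

1. *it starts at $(f,F)$ and is constant near $A$;*
2. *$j^rf^s$ takes values in $\mathcal O$ for all $s$;*
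3. *$(f^1,F^1)$ is holonomic, so $f^1$ is a family of $k$-free maps.*

*Consequently, $f\mapsto(f,d^kf)$ is a weak homotopy equivalence from the space of $k$-free maps to the space of formal $k$-free maps, both with the compact-open $C^\infty$ topology.*

Neither $k\ge2$ nor $n\ge2$ can be dropped. The $n$-torus is parallelizable but does not immerse in $\mathbb R^n$. A closed plane curve without inflections cannot have rotation number zero, although a formal one can.

**Corollary 2.** *Let $n,k\ge2$. There is a $k$-free map $M\to\mathbb R^q$ if and only if $\bigoplus_{j=1}^k\operatorname{Sym}^jTM$ is trivial. This holds for every stably parallelizable $M$.*

*When it holds, the space of $k$-free maps is weakly equivalent to $\operatorname{Map}(M,O(q))$. If moreover $M$ is closed, every continuous map $M\to\mathbb R^q$ is a uniform limit of $k$-free embeddings.*

**Corollary 3.** *Let $M$ be closed and connected.*

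1. *If $n=2$, the space of free maps $M\to\mathbb R^5$ has exactly $2\,|H^1(M;\mathbb Z/2)|$ path components.*
2. *If $n=3$, then $M$ embeds freely in $\mathbb R^9$ if and only if it is orientable.*
3. *If $n=4$ and $M$ is orientable, then $M$ embeds freely in $\mathbb R^{14}$ if and only if it is spin and has signature zero.*

Part 2 answers Trinh's question.

**Corollary 4.** *Let $M$ be closed and $n\ge2$. An immersion $M\to\mathbb R^{n(n+3)/2}$ is a $C^1$-limit of free maps if and only if its normal bundle is isomorphic to $\operatorname{Sym}^2TM$.*

### 1.3. Method and credit

The Wronskian is an affine function of $\partial_1^kf$. When the other derivatives are fixed, the values of $\partial_1^kf$ that make it positive form a half-space. So the relation is not ample, and Gromov's convex integration theorem does not apply.

Saldanha and Shapiro [SS, Lemma 8.1] make the Wronskian of a curve positive by superposing a fast rotation, which turns the curve into a "phone wire". The use of added loops goes back to Little [L]. We put a phone wire on every $x_1$-line of a chart.

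In several variables the mixed derivatives must also be controlled. We choose the radius of the wire so that $\partial_1^kf$ changes by order $\varepsilon^{-1}$, while every other column of the Wronskian changes by $O(\varepsilon)$. The wire rotates inside the hyperplane spanned by those other columns, so the term of order $\varepsilon^{-1}$ in the Wronskian vanishes. The term of order one has as its mean any chosen multiple of a function $\kappa$, which measures how the hyperplane turns in the $x_2$-direction (§3). A preliminary oscillation makes $\kappa$ nonzero wherever it is needed (§4).

Three other ideas are borrowed.

* Ball, Currie and Olver [BCO] observed that $\det(u_{xx},u_{xy},u_{yy})$ is affine in rank-one directions without being a null Lagrangian; see also Šverák [S]. This suggested that interacting oscillations could change its sign.
* The wiggled curve in Lemma 6 is inspired by holonomic approximation [EM].
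* Section 5 is an explicit instance of Gromov's convex integration [G, §2.4]. It is included to make the proof self-contained.

### 1.4. An example

The mechanism is visible in an exact formula. Put $\theta=t/\varepsilon^2$ and
$$f_\varepsilon(t,y)=\Big(t,\ y,\ ty-\varepsilon^3\cos\theta,\ \tfrac{y^2}2-4\varepsilon^3\sin\theta,\ \tfrac{y^3}6-\tfrac{t^2}2-4\varepsilon^3y\sin\theta+\tfrac{\varepsilon^4}2\cos2\theta\Big).$$
For $f=f_\varepsilon$ we have
$$\det(f_t,f_y,f_{ty},f_{yy},f_{tt})=
\begin{vmatrix}1&0&\varepsilon^{-1}\cos\theta\\0&1&4\varepsilon^{-1}\sin\theta\\-4\varepsilon\cos\theta&y&-1+4\varepsilon^{-1}y\sin\theta-2\cos2\theta\end{vmatrix}=1 .$$
As $\varepsilon\to0$, the maps $f_\varepsilon$ converge locally in $C^1$ to a polynomial map whose Wronskian is identically $-1$.

## 2. Local notation

In §§2–5 we assume $n,k\ge2$ and work in charts. Maps are defined on an open set $V\subset P\times\mathbb R^n$ and take values in a chart of $N$, identified with an open subset of $\mathbb R^q$. We write $x$ for a point of $V$ and $x_1,\dots,x_n$ for its $\mathbb R^n$-coordinates.

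Four multi-indices play a special role:
$$\tau=(k,0,0,\dots),\qquad \rho=(k-1,0,0,\dots),\qquad \beta=(k-1,1,0,\dots),\qquad \gamma=(0,k,0,\dots).$$
Put $\mathcal I=\{\alpha:1\le|\alpha|\le k\}$ and $\mathcal I'=\mathcal I\setminus\{\tau\}$. Write $\sigma<\alpha$ if $\sigma_i\le\alpha_i$ for all $i$ and $\sigma\ne\alpha$. Here $\sigma=0$ is allowed.

Let $D_\alpha f=d^kf(\partial^\alpha)$. The differential of $\exp_p^{-1}$ at $p$ is the identity, so the chain rule gives
$$D_\alpha f=\partial^\alpha f+Q_\alpha\big((\partial^\sigma f)_{\sigma<\alpha}\big)\tag{1}$$
with $Q_\alpha$ smooth. This is all that we use about the connection. For $N=\mathbb R^q$, every $Q_\alpha$ is zero.

A **pair** $(f,F)$ now consists of a map $f$ and arbitrary maps $F_\alpha:V\to\mathbb R^q$, $\alpha\in\mathcal I$. Fix an ordering of $\mathcal I'$ and define a covector and a function by
$$\nu_F(w)=\det\big((F_\alpha)_{\alpha\in\mathcal I'},\,w\big),\qquad W(F)=\nu_F(F_\tau).$$
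The pair is a formal $k$-free map exactly when $W(F)$ has no zeros.

Call the pair **almost free** if the $q-1$ vectors $F_\alpha$, $\alpha\in\mathcal I'$, are everywhere independent. Equivalently, $\nu_F$ has no zeros. In that case put $e_F=\nu_F^{\mathsf T}/|\nu_F|^2$, so that $\nu_F(e_F)=1$.

For a map $f$, we apply these definitions to $F_\alpha=D_\alpha f$ and write $\nu_f$, $W(f)$ and $e_f$.

Perturbations are measured by
$$[u]=\max\big\{\sup|\partial^\alpha u|\ :\ 0\le|\alpha|\le k,\ \alpha\ne\tau\big\}.$$
This dominates the $C^{k-1}$ norm. By (1), $D_\alpha f$ does not involve $\partial^\tau f$ when $\alpha\in\mathcal I'$. Hence, if $f$ is almost free, $u$ is supported in a fixed compact set and $[u]$ is small, then
$$f+u\ \text{ is almost free},\qquad \nu_{f+u}=\nu_f+O([u]).\tag{2}$$

All our perturbations are compactly supported and uniformly small, so the perturbed maps stay in the target chart. All $O(\cdot)$ estimates are uniform on compact sets. Their constants may depend on any data fixed before the frequency is chosen.

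For a $2\pi$-periodic function of $\theta$ with mean zero, $\partial_\theta^{-1}$ denotes the primitive with mean zero.

## 3. The phone wire

Let $g$ be an almost free map. Let $\Lambda_g$ be the $q\times q$ matrix of derivatives of $Q_\beta$ with respect to its argument $\partial^\rho f$, evaluated along $g$. For $w:V\to\mathbb R^q$ put $\mathcal D_gw=\partial_2w+\Lambda_gw$. Define
$$\kappa(g)=\nu_g\big(\mathcal D_g(D_\gamma g)\big).$$
By (1),
$$\kappa(g)=\nu_g(\partial_2^{k+1}g)+\kappa_0(j^kg)\tag{3}$$
for a smooth function $\kappa_0$ of the $k$-jet. For $N=\mathbb R^q$, both $\Lambda_g$ and $\kappa_0$ vanish.

**Lemma 5.** *Let $g$ be almost free and let $a,b\in C_c^\infty(V)$. There are maps $u_\varepsilon$, supported in $\operatorname{supp}a\cup\operatorname{supp}b$, such that as $\varepsilon\to0$,*
$$[u_\varepsilon]=O(\varepsilon),\qquad W(g+u_\varepsilon)=W(g)+ab\,\kappa(g)+O(\varepsilon).$$

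*Proof.* Write $G_\alpha=D_\alpha g$, $\nu=\nu_g$, $e=e_g$, $\mathcal D=\mathcal D_g$ and $\kappa=\kappa(g)$. Put $\kappa'=\nu(\mathcal DG_\beta)$. Define
$$U(x,\theta)=-2a\,G_\gamma\cos\theta+b\,G_\beta\sin\theta,\qquad
R(x,\theta)=ab\kappa\cos2\theta-\tfrac12b^2\kappa'\sin2\theta,$$
and
$$u_\varepsilon=\Big(\varepsilon^{2k-1}\,\partial_\theta^{-(k-1)}U-\varepsilon^{2k}\,(\partial_\theta^{-k}R)\,e\Big)\Big|_{\theta=x_1/\varepsilon^2}.$$
Below, all functions of $\theta$ are evaluated at $\theta=x_1/\varepsilon^2$.

Each $x_1$-derivative costs at most a factor $\varepsilon^{-2}$, and the other derivatives cost nothing. Thus $\partial^\alpha u_\varepsilon=O(\varepsilon^{2(k-\alpha_1)-1})$. In particular $[u_\varepsilon]=O(\varepsilon)$. More precisely,
$$\begin{aligned}
\partial^\alpha u_\varepsilon&=O(\varepsilon^3)\quad\text{if }\alpha_1\le k-2,\\
\partial^\rho u_\varepsilon&=\varepsilon U+O(\varepsilon^2),\\
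\partial^\beta u_\varepsilon&=\varepsilon\,\partial_2U+O(\varepsilon^2),\\
\partial^\tau u_\varepsilon&=\varepsilon^{-1}\partial_\theta U-Re+O(\varepsilon).
\end{aligned}$$

Put $\tilde G_\alpha=D_\alpha(g+u_\varepsilon)$ and $\tilde\nu=\nu_{g+u_\varepsilon}$. By (2), $\tilde\nu=\nu+O(\varepsilon)$.

The index $\gamma$ and all indices below it have first entry $0\le k-2$. This is where $k\ge2$ is used. Every $\sigma<\beta$ other than $\rho$ has $\sigma_1\le k-2$. Therefore (1) gives
$$\tilde G_\gamma=G_\gamma+O(\varepsilon^3),\qquad
\tilde G_\beta=G_\beta+\varepsilon\,\mathcal DU+O(\varepsilon^2),\tag{4}$$
$$\tilde G_\tau=G_\tau+\varepsilon^{-1}\partial_\theta U-Re+O(\varepsilon).\tag{5}$$

Since $\beta,\gamma\in\mathcal I'$, the covector $\nu$ annihilates $G_\beta$ and $G_\gamma$. So the terms containing derivatives of $a$ and $b$ drop out of $\nu(\mathcal DU)$, and
$$\nu(\mathcal DU)=-2a\kappa\cos\theta+b\kappa'\sin\theta .$$
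Likewise, $\tilde\nu$ annihilates $\tilde G_\beta$ and $\tilde G_\gamma$. Applying $\tilde\nu$ to (4) gives
$$\tilde\nu(G_\gamma)=O(\varepsilon^3),\qquad
\tilde\nu(G_\beta)=\varepsilon\,(2a\kappa\cos\theta-b\kappa'\sin\theta)+O(\varepsilon^2).$$
As $\partial_\theta U=2aG_\gamma\sin\theta+bG_\beta\cos\theta$, we obtain
$$\varepsilon^{-1}\tilde\nu(\partial_\theta U)
=2ab\kappa\cos^2\theta-b^2\kappa'\sin\theta\cos\theta+O(\varepsilon)
=ab\kappa+R+O(\varepsilon).$$
Finally, apply $\tilde\nu$ to (5):
$$W(g+u_\varepsilon)=W(g)+(ab\kappa+R)-R+O(\varepsilon).\qquad\blacksquare$$

## 4. Making the Wronskian positive

Lemma 5 gains nothing at the zeros of $\kappa$. We therefore first arrange that the Wronskian is already positive there. This uses the following periodic function.

**Lemma 6.** *There is a smooth function $\Phi(t,y)$ on the torus $(\mathbb R/2\pi\mathbb Z)^2$ such that $\partial_t^k\Phi\ge1$ at every point where $\partial_y^{k+1}\Phi=0$.*

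*Proof.* Let $S(y)$ be an odd $2\pi$-periodic triangular wave of amplitude 3, with its corners rounded symmetrically. Then $S$ is smooth and odd, the set $J=\{|S|\le2\}$ consists of two disjoint closed arcs, and $S''=0$ on $J$. Let $h:\mathbb R\to\mathbb R$ be smooth, odd, zero on $[-1,1]$ and positive on $(1,\infty)$.

We choose three smooth functions on the torus.

* Put $\Phi_1=\partial_t^{-k}\big(2S(y)\cos t-\cos2t\big)$. Then $\partial_y^{k+1}\Phi_1=0$ for $y\in J$.
* Choose $\Phi_2$ with $\partial_y^{k+1}\Phi_2=S(y)-\cos t$ for $y\in J$. To obtain it, integrate $k+1$ times in $y$ near each arc and multiply by a cutoff function.
* Put $\Phi_3(y)=\partial_y^{-(k+1)}(h\circ S)$. This is defined because $h\circ S$ is odd and so has mean zero.

Fix $\delta>0$ with $\delta|\partial_t^k\Phi_2|\le1$, and put
$$\Phi=2\Phi_1+\delta\Phi_2+C\Phi_3 .$$
On $\{|S|\ge2\}$ the function $|h\circ S|$ has a positive lower bound. So we can fix $C>0$ so large that $\partial_y^{k+1}\Phi$ has no zeros there.

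For $y\in J$ we have
$$\partial_y^{k+1}\Phi=\delta\,(S(y)-\cos t)+C\,h(S(y)).$$
If $|S(y)|>1$, both terms are nonzero and have the sign of $S(y)$. At a zero we therefore have $|S(y)|\le1$, and then $S(y)=\cos t$. At such a point
$$\partial_t^k\Phi=2(2\cos^2t-\cos2t)+\delta\,\partial_t^k\Phi_2\ge 2-1=1.\qquad\blacksquare$$

**Proposition 7.** *Let $f$ be almost free on $V$ and let $K\subset V$ be compact. Let $\chi\in C_c^\infty(V)$ be nonnegative, with $W(f)+\chi>0$ on $K$. Then there is $u$, supported in $\operatorname{supp}\chi$ and with $[u]$ arbitrarily small, such that $W(f+u)>0$ on $K$.*

*Proof.* **Step 1: preparation.** For large $\lambda$ put $g=f+w$, where
$$w=\lambda^{-k(k+2)}\,\chi\;\Phi(\lambda^{k+2}x_1,\lambda^{k+1}x_2)\;e_f .$$
Then $\partial^\alpha w=O(\lambda^{E(\alpha)})$, where
$$E(\alpha)=-(k+2)(k-\alpha_1-\alpha_2)-\alpha_2 .$$
If $|\alpha|\le k$ and $\alpha\ne\tau$, then $E(\alpha)\le-1$. Hence $[w]=O(\lambda^{-1})$. By (2), $g$ is almost free and $\nu_g=\nu_f+O(\lambda^{-1})$.

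Using $(k+1)^2-k(k+2)=1$, we also have
$$\partial_1^kw=\chi\,(\partial_t^k\Phi)\,e_f+O(\lambda^{-1}),\qquad
\lambda^{-1}\partial_2^{k+1}w=\chi\,(\partial_y^{k+1}\Phi)\,e_f+O(\lambda^{-1}).$$
In particular, $j^kg(K)$ stays in a fixed compact set as $\lambda\to\infty$. By (1) and (3), on $K$ we get
$$\big(W(g),\ \lambda^{-1}\chi\,\kappa(g)\big)=\Psi(x,\lambda^{k+2}x_1,\lambda^{k+1}x_2)+O(\lambda^{-1}),\tag{6}$$
where $\Psi:K\times(\mathbb R/2\pi\mathbb Z)^2\to\mathbb R^2$ is
$$\Psi(x,t,y)=\Big(W(f)(x)+\chi(x)\,\partial_t^k\Phi(t,y),\ \ \chi(x)^2\,\partial_y^{k+1}\Phi(t,y)\Big).$$

Suppose that the second component of $\Psi$ vanishes at some point. Then either $\chi=0$ there or, by Lemma 6, $\partial_t^k\Phi\ge1$. In both cases the first component is at least $W(f)+\chi>0$. So the image of $\Psi$ is disjoint from the closed ray $(-\infty,0]\times\{0\}$.

This image is compact and does not depend on $\lambda$. Hence, for large $\lambda$, the left side of (6) also avoids the ray. Fix such a $\lambda$, with $[w]$ as small as desired. Then at every point of $K$,
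$$W(g)>0\quad\text{or}\quad\chi\,\kappa(g)\ne0 .$$

**Step 2: the phone wire.** On the compact set $K\cap\{W(g)\le0\}$, the function $(\chi\kappa(g))^2$ has a positive lower bound. So there is $C>0$ with
$$W(g)+C\,(\chi\kappa(g))^2>0\quad\text{on }K .$$
Apply Lemma 5 to the now fixed map $g$, with $a=C\chi\kappa(g)$ and $b=\chi$. For small $\varepsilon$, the map $u=w+u_\varepsilon$ has the required properties. $\blacksquare$

## 5. Convex integration for almost free pairs

The **defects** of a pair $(f,F)$ are $\Delta_\alpha=F_\alpha-D_\alpha f$. The pair is $r$-holonomic exactly when $\Delta_\alpha=0$ for $|\alpha|\le r$. We say that a homotopy is *supported* in a set if it is constant outside that set.

We use an explicit family of loops in $\mathbb C\setminus\{0\}$. Choose a smooth function $\psi:\mathbb R/2\pi\mathbb Z\to[0,4]$ with mean 1, supported in $\{\cos\theta\ge\frac12\}$. This is possible because that arc is one third of the circle. For $z\in\mathbb C$ put
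$$\Gamma(z,\theta)=\exp\big(10|z|^2e^{i\theta}\big)+z\,\psi(\theta).$$
Then
$$\Gamma(0,\theta)=1,\qquad \Gamma(z,\cdot)\text{ has mean }1+z,\qquad \Gamma(z,\theta)\ne0.\tag{7}$$
The second property follows from the power series of the exponential. For the third, note that on $\operatorname{supp}\psi$ the first term has modulus at least $1+5|z|^2>4|z|$.

**Lemma 8.** *Let $(f,F)$ be an almost free pair and let $1\le m\le k$. Let $\xi\in\mathbb R^n$ have second coordinate 1, and let $v\in C_c^\infty(V,\mathbb R^q)$. There is a homotopy $(f^s,F^s)$ of almost free pairs, starting at $(f,F)$ and supported in $\operatorname{supp}v$, such that $f^s$ is arbitrarily $C^{m-1}$-close to $f$ and*
$$\Delta^s_\alpha=\Delta_\alpha\quad(|\alpha|<m),\qquad
\Delta^s_\alpha=\Delta_\alpha+s\,\xi^\alpha v\quad(|\alpha|=m).$$

*Proof.* Put $\ell_\alpha=\xi^\alpha$ if $|\alpha|=m$, and $\ell_\alpha=0$ otherwise. The index $\eta=(0,m,0,\dots)$ lies in $\mathcal I'$, and $\ell_\eta=1$. Let
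$$L=\operatorname{span}\{F_\alpha-\ell_\alpha F_\eta:\ \alpha\in\mathcal I'\setminus\{\eta\}\}.$$
At each point $\mathbb R^q=L\oplus\mathbb RF_\eta\oplus\mathbb Re_F$. By column operations, for $c\in\mathbb R^q$,
$$(F_\alpha+\ell_\alpha c)_{\alpha\in\mathcal I'}\text{ is independent}\iff F_\eta+c\notin L.\tag{8}$$

For $z\in\mathbb C$ put $\iota(z)=(\operatorname{Re}z)F_\eta+(\operatorname{Im}z)e_F$. Decompose $v=v_L+\iota(z)$, where $v_L(x)\in L_x$ and $z:V\to\mathbb C$ are smooth. Define
$$c^s(x,\theta)=s\,v_L+\iota\big(\Gamma(sz,\theta)-1\big).$$
By (7), the loop $c^s$ has mean $sv$ and vanishes wherever $sv=0$. It also satisfies $F_\eta+c^s\notin L$.

For large $\lambda$ put
$$f^s=f+\lambda^{-m}\,\partial_\theta^{-m}(c^s-sv)\big|_{\theta=\lambda\,\xi\cdot x},$$
$$F^s_\alpha=\begin{cases}D_\alpha f^s+\Delta_\alpha+s\,\ell_\alpha v,&|\alpha|\le m,\\ F_\alpha,&|\alpha|>m.\end{cases}$$
The initial value, the support and the defects are as stated. Also $f^s-f=O(\lambda^{-1})$ in $C^{m-1}$.

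By (1), for $|\alpha|\le m$ we have $D_\alpha f^s=D_\alpha f+\ell_\alpha(c^s-sv)+O(\lambda^{-1})$. Hence, for all $\alpha\in\mathcal I$,
$$F^s_\alpha=F_\alpha+\ell_\alpha\,c^s(x,\lambda\,\xi\cdot x)+O(\lambda^{-1}).$$
The triple $(s,x,\theta)$ ranges over a compact set when $x\in\operatorname{supp}v$. So (8) shows that all these pairs are almost free for large $\lambda$. $\blacksquare$

**Proposition 9.** *Let $0\le r\le k-1$. Let $(f,F)$ be an $r$-holonomic almost free pair that is holonomic near a relatively closed set $A\subset V$. Let $K\subset V$ be compact. Then $(f,F)$ can be deformed, through $r$-holonomic almost free pairs, to a pair that is holonomic near $K$. The homotopy is supported in a compact subset of $V\setminus A$ and moves $f$ arbitrarily little in $C^r$.*

*Proof.* Choose $\zeta\in C_c^\infty(V)$ equal to 1 on a neighbourhood $V'$ of $K$. We treat $m=r+1,\dots,k$ in turn.

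A homogeneous polynomial that vanishes on the hyperplane $\{\xi_2=1\}$ is zero. So we can choose points $\xi_{(j)}$ in this hyperplane whose vectors of monomials $(\xi_{(j)}^\alpha)_{|\alpha|=m}$ form a basis. For the current defects, write
$$-\zeta\Delta_\alpha=\sum_j\xi_{(j)}^\alpha\,v_j\qquad(|\alpha|=m).$$
Each $v_j$ is a linear combination of the $\zeta\Delta_\alpha$ with constant coefficients. It therefore has compact support in $V\setminus A$.

Apply Lemma 8 successively to each $(\xi_{(j)},v_j)$. The defects of order $m$ become $(1-\zeta)\Delta_\alpha$, and those of lower order do not change. The pair stays holonomic near $A$. Since $m-1\ge r$, the change in $f$ is arbitrarily small in $C^r$.

After the stage $m=k$, all defects vanish on $V'$. $\blacksquare$

## 6. Proof of Theorem 1

**Proposition 10.** *Let $V$ be connected. Proposition 9 remains true if "almost free pair" is replaced throughout by "formal $k$-free map".*

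*Proof.* Order $\mathcal I'$ so that $W(F)>0$ on $V$.

**Step 1.** Apply Proposition 9. It gives a homotopy of almost free pairs from $(f,F)$ to a pair $(f',F')$ that is holonomic on an open neighbourhood $V'$ of $K$.

**Step 2.** The compact set $K\cap\{W(f')\le0\}$ is disjoint from $A$, because $F'=F$ on $A$. Choose a nonnegative $\chi\in C_c^\infty(V'\setminus A)$ with $W(f')+\chi>0$ on $K$. Let $u$ be given by Proposition 7 on $V'$.

Continue the homotopy by the maps $f'+su$. As the second member of the pair, take $d^k(f'+su)$ on $V'$ and $F'$ outside $\operatorname{supp}\chi$. These agree on the overlap. By (2), the pairs are almost free if $[u]$ is small.

Concatenate the two homotopies smoothly. We get a homotopy $(f^s,\hat F^s)$, $s\in[0,1]$, of $r$-holonomic almost free pairs. It is supported in a compact subset of $V\setminus A$ and moves $f$ arbitrarily little in $C^r$. Its endpoint is holonomic on $V'$ and has $W>0$ on $K$.

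**Step 3.** It remains to make the intermediate pairs formally $k$-free. The set
$$Z=\{(s,x)\in[0,1]\times V:\ W(\hat F^s)(x)\le0\}$$
is compact. It is disjoint from the closed set
$$Y=(\{0\}\times V)\cup([0,1]\times A)\cup(\{1\}\times K).$$
Choose a smooth function $\varphi\ge0$ on $[0,1]\times V$, with compact support disjoint from $Y$, that is so large on $Z$ that $W(\hat F^s)+\varphi>0$ everywhere. Put
$$F^s_\tau=\hat F^s_\tau+\varphi\,e_{\hat F^s},\qquad F^s_\alpha=\hat F^s_\alpha\quad(\alpha\in\mathcal I').$$
Then $W(F^s)=W(\hat F^s)+\varphi>0$, so each $(f^s,F^s)$ is a formal $k$-free map. It is still $r$-holonomic, because $|\tau|=k>r$. Since $\varphi$ vanishes near $Y$, the homotopy starts at $(f,F)$, is supported in a compact subset of $V\setminus A$, and ends at a pair that is holonomic near $K$. $\blacksquare$

**Proof of Theorem 1.** Cover $P\times M$ by compact sets $K_1,K_2,\dots$, and choose connected, relatively compact open sets $V_i\supset K_i$ such that:

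* the family $(\overline V_i)$ is locally finite;
* $\overline V_i$ projects into a chart of $M$;
* $f(\overline V_i)$ lies in a chart $N_i$ of $N$.

Shrink $\mathcal O$ so that every jet in $\mathcal O$ over a point of $\overline V_i$ has its target in $N_i$. By local finiteness, $\mathcal O$ is still open.

Put $A_i=A\cup K_1\cup\dots\cup K_{i-1}$. Suppose that the family has been made holonomic near $A_i$, with its $r$-jet in $\mathcal O$. Apply Proposition 10 in $V_i$, with the closed set $A_i\cap V_i$ and the compact set $K_i$. Take the change small enough in $C^r$ that the $r$-jets stay in $\mathcal O$. The homotopy has compact support in $V_i\setminus A_i$, so it extends to $P\times M$. The new family is holonomic near $A_{i+1}$.

Run the $i$-th homotopy during the time interval $[1-2^{1-i},\,1-2^{-i}]$, reparametrized to be stationary near the ends. Every point has a neighbourhood on which only finitely many of these homotopies are nonconstant. So the concatenation extends smoothly to $s=1$ and has properties 1–3.

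The last assertion follows in the usual way. Take $P$ to be a disc and $A=\partial P\times M$. Consider a continuous family of formal $k$-free maps that is holonomic over $\partial P$. A radial reparametrization makes it holonomic near $A$. Invertibility is an open condition, so we may then smooth $f$ and the defect $F-d^kf$ in the parameter, keeping the defect zero near $A$. Properties 1 and 3, with $r=0$, now show that all relative homotopy sets are trivial. $\blacksquare$

## 7. Proofs of the corollaries

**Proof of Corollary 2.** A formal $k$-free map to $\mathbb R^q$ consists of an arbitrary map and a trivialization of $T^{(k)}M$. If trivializations exist, they form a space homeomorphic to $C^\infty(M,GL_q(\mathbb R))$, which is weakly equivalent to $\operatorname{Map}(M,O(q))$. Theorem 1 with $r=0$ gives the existence criterion, the weak homotopy type and the $C^0$-density of $k$-free maps.

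If $M$ is closed, the $k$-free maps form an open set in $C^\infty(M,\mathbb R^q)$. Embeddings are dense in $C^\infty(M,\mathbb R^q)$ by Whitney's theorem, since $q\ge n(n+3)/2\ge2n+1$. So $k$-free maps can be approximated by $k$-free embeddings.

Finally, a stably trivial bundle of rank greater than $n$ over $M$ is trivial. If $M$ is stably parallelizable, then $\mathbb R\oplus TM$ is trivial. Hence so is
$$\operatorname{Sym}^k(\mathbb R\oplus TM)\cong\mathbb R\oplus T^{(k)}M .$$
Thus $T^{(k)}M$ is stably trivial of rank $q>n$, and so it is trivial. $\blacksquare$

**Proof of Corollary 3.** Put $E=TM\oplus\operatorname{Sym}^2TM$ and $w_i=w_i(M)$. By the splitting principle, if $w(TM)=\prod_i(1+a_i)$, then
$$w(E)=\prod_i(1+a_i)\prod_{i<j}(1+a_i+a_j).$$

(1) For a closed surface $w_2=w_1^2$, so $w(E)=(1+w_1+w_2)(1+w_1)=1$. A bundle of rank 5 over a surface with vanishing $w_1$ and $w_2$ is trivial. So the path components correspond to $[M,O(5)]$. Since $\pi_1SO(5)=\mathbb Z/2$ and $\pi_2SO(5)=0$, this set is in bijection with $\mathbb Z/2\times H^1(M;\mathbb Z/2)$.

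(2) For $n=3$ we have $w_1(E)=w_1$, so orientability is necessary. It is sufficient because orientable 3-manifolds are parallelizable.

(3) For $n=4$ and $w_1=0$, the formula gives $w_2(E)=w_2$. Let $\pm x,\pm y$ be the Chern roots of $TM\otimes\mathbb C$. The nonzero roots of its symmetric square are $\pm2x$, $\pm2y$, $\pm(x+y)$ and $\pm(x-y)$. Hence $p_1(E)=7p_1(M)$. So if $E$ is trivial, then $M$ is spin and, by the signature theorem, has signature zero.

Conversely, a stable spin bundle over a 4-complex is classified by the class $\frac12p_1$. Here $H^4(M;\mathbb Z)=\mathbb Z$, so a spin $M$ of signature zero is stably parallelizable. Corollary 2 applies. $\blacksquare$

**Proof of Corollary 4.** Let $f$ be an immersion. We have $T^{(2)}M/TM\cong\operatorname{Sym}^2TM$. So $df$ extends to an isomorphism $F:T^{(2)}M\to M\times\mathbb R^q$ exactly when the normal bundle of $f$ is isomorphic to $\operatorname{Sym}^2TM$. In that case $(f,F)$ is 1-holonomic, and Theorem 1 with $r=1$ gives the approximation.

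Conversely, a free map in this dimension has normal bundle isomorphic to $\operatorname{Sym}^2TM$, and $C^1$-close immersions have isomorphic normal bundles. $\blacksquare$
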